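\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.09in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\tg}{\mathsf t}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\title[Upper bounds on the number of limit cycles]{Upper bounds on the number of limit cycles for random polynomial vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, outside a set of relative measure $e^{-k}$, a planar polynomial vector field of degree $d$ has at most $(d+k)^C$ limit cycles, where $C$ is an absolute constant. In particular, the polynomial bound that Smale asked for in Hilbert's sixteenth problem holds on average.
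\end{abstract}

\maketitle

\section{Introduction}

Let $\V_d$ be the space of vector fields $X$ on $\R^2$ whose components are real polynomials of degree at most $d\geq 1$, and let $\|X\|$ be the Euclidean norm of the coefficient vector. We write $N(X)$ for the number of closed orbits of $X$ in the whole plane. It bounds the number of limit cycles, and equals it when finite. Hilbert's sixteenth problem asks for a bound on the number of limit cycles in terms of $d$, and the thirteenth problem on Smale's list \cite{Sm} asks for one of the form $d^C$. Christopher and Lloyd \cite{CL} constructed fields with $c\,d^2\log d$ limit cycles. Explicit upper bounds, of iterated exponential type, have been found in restricted settings, such as Abelian integrals \cite{BNY}, Li\'enard equations \cite{IP}, and quadratic fields away from degenerations \cite{IL}. Brudnyi \cite{Br} began the study of the probabilistic version of the problem, and bounded the average number of cycles in a fixed disc for small perturbations of a linear center (see also \cite{KLN}). Lundberg \cite{Lu} took up the global problem and proved $\mathbb E N\geq cd$ for the Kostlan--Shub--Smale ensemble. To our knowledge, no polynomial upper bound for the global average, or even for the median, has been available.

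Our main result is the following.

\begin{theo}\label{main}
Let the coefficients of $X\in\V_d$ be independent standard Gaussian variables. Then for every $k\geq 1$,
$$\mathbb P\left\{N(X)>(d+k)^C\right\}\leq e^{-k},$$
where $C$ is an absolute constant.
\end{theo}

Since $N$ is invariant under scaling, this is a statement about Lebesgue measure on the unit ball of $\V_d$. With $k=d$, it says that Smale's bound holds for all but a fraction $e^{-d}$ of the fields of degree $d$. The tail is so thin that the choice of ensemble hardly matters. In the Kostlan--Shub--Smale ensemble the coefficients are independent centered Gaussians, and that of $x_1^ix_2^j$ has variance $d!/(i!\,j!\,(d-i-j)!)$.

\begin{theo}\label{kostlan}
In the Kostlan--Shub--Smale ensemble, $\mathbb E N(X)\leq d^C$ for all $d\geq 2$.
\end{theo}

Both statements are cases of a general one.

\begin{theo}\label{general}
Let $X\in\V_d$ be random, and suppose that the law of $X/\|X\|$ has density at most $e^B$ with respect to the uniform probability measure on the unit sphere. Then for all $k,q\geq1$,
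$$\mathbb P\left\{N(X)>(d+B+k)^C\right\}\leq e^{-k},\qquad \mathbb E\,N(X)^q\leq (d+B+q)^{Cq}.$$
\end{theo}

For instance, fix \emph{any} $X_0\in\V_d$ with $\|X_0\|\leq1$. The average of $N$ over the ball of radius $r\leq 1$ around $X_0$ is at most $(d+\log(2/r))^C$.

The proofs rest on a deterministic bound. It counts the limit cycles that are trapped between transversal curves, and it depends only polylogarithmically on all quantitative parameters.

\begin{theo}\label{core}
Let $K\geq2$ and let $Y$ be a polynomial vector field of degree at most $K$ with $\|Y\|\leq e^K$. Let $\Gamma_1,\dots,\Gamma_m$ be disjoint $C^1$ Jordan curves in the disc $\{|x|\leq e^K\}$, each inside the next, with outer unit normals $\nu_i$. Suppose that
$$|Y|\geq e^{-K}\quad\text{and}\quad(-1)^i\,Y\cdot\nu_i\geq e^{-K}|Y|\qquad\text{on }\Gamma_i .$$
Then $m\leq K^C$, where $C$ is an absolute constant.
\end{theo}

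The strategy comes from Hezari's work \cite{He} on nodal sets of Gevrey manifolds. There, Rolle's theorem and derivative estimates show that an eigenfunction is exponentially small on a good part of any line that carries many zeros, and a sublevel set estimate shows that such lines have exponentially small measure. We apply this to the displacement function of a return map. The sublevel set estimate is replaced by an area inequality for Duff's rotated vector fields \cite{Du}. The main obstacle is that return maps obey no useful derivative estimates. We get around it by writing them, up to a tiny error, as compositions of polynomially many algebraic functions, and by using monotonicity to make the complexities of the factors add instead of multiply.

Zeros of displacement functions were counted through growth estimates already in \cite{Br,IP,IL}. Cutting at levels of derivatives and near singularities of algebraic functions is borrowed from Yomdin \cite{Y1,Y2}. Kaloshin and Hunt \cite{KH} counted periodic points of maps by showing that nearly degenerate ones are rare.

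Our results neither use nor imply a bound valid for every field of degree $d$. We have not optimized $C$, and we do not decide whether Lundberg's linear lower bound is sharp.

\section{Rotated vector fields and semialgebraic sets}

We identify $\R^2$ with $\C$ and put $\jx=(1+|x|^2)^{1/2}$. The letters $C$ and $c$ denote positive absolute constants that may change from line to line, and $K$ is an integer larger than a suitable absolute constant. In Sections \ref{s3}--\ref{s5} we assume $K\geq d$ and write
$$A\lesssim B\quad\text{for}\quad A\leq \exp(K^C)\,B .$$
We use three elementary facts freely: a closed orbit encloses a zero of the field, it meets a transversal arc at most once, and it does not meet a transversal Jordan curve.

\subsection{Rotated vector fields}
Let $X_\theta=e^{i\theta}X$ and let $\phi$ be a local argument of $X$. Along a trajectory of $X$, a prime denotes the derivative in arclength $s$, and we put
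$$\tg=e^{i\phi},\qquad \nu=i\tg,\qquad a=\partial_\nu\phi=\dv(X/|X|).$$
The next proposition is essentially contained in \cite{Du}.

\begin{prop}\label{duff}
The union $U$ of the closed orbits of all the fields $X_\theta$ is open. There is a smooth function $\Theta:U\to\R/\pi\Z$ such that $\{\Theta=\theta\}$ is the union of the closed orbits of $X_\theta$. If $0$ is a regular value of $\Theta$, then on each closed orbit of $X$ the function $n=1/\partial_\nu\Theta$ satisfies
\begin{equation}\label{ode} n'=an+1 .\end{equation}
\end{prop}

\begin{proof}
If $\theta\not\equiv\theta'$ modulo $\pi$, a closed orbit of $X_\theta$ is transversal to $X_{\theta'}$, so it meets no closed orbit of $X_{\theta'}$. Thus $\Theta$ is well defined. The normal variation with respect to $\theta$ of the trajectory from a fixed point solves \eqref{ode} with initial value $0$, so it is positive after one turn around a closed orbit. Hence the return map has nonzero $\theta$-derivative. By the implicit function theorem, $U$ is open and $\Theta$ is smooth.

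Near a closed orbit of $X$, extend $\tg$ as $e^{i(\phi+\Theta)}$. Then $\nabla\Theta=b\,i\tg$ for a function $b$, and so $\dv(b\tg)=0$. On the orbit $\dv\tg=a+b$, which gives $b'=-ab-b^2$. This is \eqref{ode} for $n=1/b$.
\end{proof}

The function $n$ is the speed at which the orbit moves when the field is rotated. It has constant sign, and the sign changes when $X$ is replaced by $-X$. When studying one orbit, we may therefore assume $n>0$.

\subsection{Semialgebraic sets}\label{semi}
Call a semialgebraic subset of a Euclidean space of bounded dimension \emph{simple} if it is described by at most $K^C$ real polynomials of degree at most $K^C$. No condition is put on the coefficients. A function is simple if its graph is. When the number of variables is fixed, quantifier elimination and cylindrical decomposition have polynomial bounds \cite[Chapters 5, 11, 14]{BPR}. We use this in the following form.
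\begin{itemize}
\item A set defined from simple sets by a first order formula of bounded length is simple.
\item A simple set is a disjoint union of at most $K^C$ simple connected cells.
\item After removing $K^C$ points from its domain, a simple function of one variable is real analytic on each remaining interval, and satisfies there an irreducible polynomial equation of degree at most $K^C$.
\end{itemize}

\section{The measure of nearly degenerate vector fields}\label{s3}

Suppose $X$ has at most $d^2$ zeros. By B\'ezout's theorem this holds almost surely. Define
$$w(x)=\frac1{\jx^2\log^{3/2}(2+|x|)}+\sum_{X(z)=0}\frac{\mathbf 1_{\{|x-z|\leq1\}}}{|x-z|^{3/2}},\qquad \I(X)=\sum_\gamma\int_\gamma|n|\,w\,ds,$$
where $\gamma$ runs over the closed orbits of $X$. If $0$ is not a regular value of $\Theta$, we set $\I(X)=\infty$. The weight $w$ is the same for all the fields $X_\theta$. Sard's theorem and the coarea formula therefore give the area inequality
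\begin{equation}\label{area}
\int_0^\pi\I(X_\theta)\,d\theta=\int_0^\pi\!\int_{\{\Theta=\theta\}}\frac{w}{|\nabla\Theta|}\,ds\,d\theta\leq\int_{\R^2}w\,dx\leq Cd^2 .
\end{equation}
Measurability in $X$ causes no difficulty. The function $\Theta$ is jointly smooth in $(X,x)$ on an open set, and $N$ is lower semicontinuous on the set of fields for which $0$ is a regular value.

\begin{lemm}\label{good}
There are $R\lesssim1$ and $\eta\gtrsim1$ such that, with probability at least $1-e^{-K}$, the Gaussian field $X$ has the following properties.
\begin{enumerate}
\item[(G1)] $\|X\|\leq e^K$, and $X$ has at most $d^2$ zeros.
\item[(G2)] $|X(x)|\gtrsim|x|^d$ for $|x|\geq R$.
\item[(G3)] If $|x|\leq R$ and $|X(x)|\leq\eta$, then $|\det DX(x)|\geq\eta$ and $|\tr DX(x)|\geq\eta$.
\item[(G4)] $\I(X)\leq e^{2K}$.
\end{enumerate}
\end{lemm}

\begin{proof}
The law of $X$ is invariant under $X\mapsto X_\theta$, so \eqref{area} gives $\mathbb E\,\I\leq Cd^2$. By Markov's inequality, (G1) and (G4) fail with probability at most $Cd^2e^{-2K}$. From now on we assume (G1).

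Let $X^{\rm top}$ be the homogeneous part of degree $d$. At a fixed point of the unit circle, its components are independent Gaussians of variance at least $2^{-d}$. So $|X^{\rm top}|\leq2\eta_0$ there with probability $\lesssim\eta_0^2$. A union bound over a net of $\lesssim\eta_0^{-1}$ points shows that $|X^{\rm top}|\geq\eta_0$ on the whole circle, except with probability $\lesssim\eta_0$. Taking $\eta_0=\exp(-K^C)$ with $C$ large, we obtain (G2).

For fixed $x$, condition on the coefficients of degree at least two. Then $(X(x),DX(x))\in\R^6$ is a volume preserving affine image of the six remaining coefficients, so its density is at most $1$. Among matrices of norm $\lesssim1$, those whose determinant or trace is at most $2\eta$ in modulus form a set of measure $\lesssim\eta^{1/2}$. Thus (G3), with $2\eta$ in place of $\eta$, fails at a given point with probability $\lesssim\eta^{5/2}$. A union bound over a net of $\lesssim\eta^{-2}$ points shows that (G3) fails with probability $\lesssim\eta^{1/2}$. We take $\eta=\exp(-K^C)$ with $C$ large.
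\end{proof}

\section{Proof in the Gaussian case}\label{s4}

In this section we deduce Theorem \ref{main} from Theorem \ref{core} and from the following lemma, which is proved in Section \ref{s5}.

\begin{lemm}\label{orbits}
Suppose $X$ satisfies {\rm(G1)--(G4)}. Then at every point $x$ of every closed orbit of $X$,
$$|X(x)|\gtrsim\jx^d,\qquad\log\jx\lesssim1,\qquad|n|\lesssim\jx .$$
\end{lemm}

We first fix a local length scale. By (G1) there is $M\lesssim1$ such that $|D^jX(y)|\leq M\jx^{d-j}$ for $j\leq2$ and $|y-x|\leq\jx/2$. Put
$$\ell(x)=\frac{|X(x)|}{10M\jx^{d-1}}\leq\frac{\jx}{10}.$$
On the disc of radius $\ell=\ell(x)$ around $x$ we have
\begin{equation}\label{scale}
|X-X(x)|\leq\frac{|X(x)|}{10},\qquad|\nabla\phi|\leq\frac1{9\ell},\qquad|\nabla^2\phi|\leq\frac1{\ell^2}.
\end{equation}

\subsection{Reduction to transversal curves}

\begin{lemm}\label{collar}
Suppose $X$ satisfies {\rm(G1)--(G4)}. Every closed orbit $\gamma$ has a closed annular neighborhood that meets no other closed orbit. The field crosses one of its boundary curves inward and the other outward. On each boundary curve $\Gamma$, with unit normal $\nu_\Gamma$,
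\begin{equation}\label{trans}
\log\jx\lesssim1,\qquad|X|\gtrsim\jx^d,\qquad|X\cdot\nu_\Gamma|\gtrsim|X| .
\end{equation}
\end{lemm}

\begin{proof}
By Lemma \ref{orbits} there is $1\leq\Lambda\lesssim1$ with $|n|\leq\Lambda\ell$ on $\gamma$. Consider the curves
$$\Gamma_\tau(s)=\gamma(s)+\tau n(s)\nu(s),\qquad|\tau|\leq\tau_0=c\Lambda^{-2}.$$
We check that $(s,\tau)\mapsto\Gamma_\tau(s)$ is injective. Take the square of side $\ell(x)$ centered at $x\in\gamma$, with sides parallel to $\tg$ and $\nu$. Segments parallel to $\nu$ in this square are transversal, so $\gamma$ meets the square in a single graph, of curvature at most $1/\ell(x)$. Suppose the normal segments at $x\neq x'$ meet, with $\ell(x')\leq\ell(x)$. Both have length at most $2c\ell(x)$, so $x'$ lies on this graph. The curvature bound rules this out.

We have $\Gamma_\tau'=(1-\tau n\phi')\tg+\tau n'\nu$, where $|n\phi'|$ and $|n'|$ are at most $2\Lambda$. So the argument of $\Gamma_\tau'$ is $\phi(\gamma)+\tau n'+O(\tau^2\Lambda^2)$. By \eqref{scale}, the argument of $X$ at $\Gamma_\tau(s)$ is $\phi(\gamma)+\tau an+O(\tau^2\Lambda^2)$. By \eqref{ode}, the difference is $\tau+O(\tau^2\Lambda^2)$, which lies between $\tau/2$ and $2\tau$.

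Hence $\Gamma_\tau$ is a transversal Jordan curve for $\tau\neq0$, and meets no closed orbit. The curves $\Gamma_{\pm\tau_0}$ are crossed in opposite directions and satisfy \eqref{trans}.
\end{proof}

\subsection{Compression of the plane and the proof of Theorem \ref{main}}
The curves of Lemma \ref{collar} may be doubly exponentially large in $K$. We bring them into the range of Theorem \ref{core} by a radial change of variables.

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
It suffices to show that (G1)--(G4) imply $N(X)\leq K^C$. The theorem then follows from Lemma \ref{good}, with $K$ equal to $\lceil d+k\rceil$ plus an absolute constant.

Suppose $X$ has at least $2md^2$ closed orbits. Some zero of $X$ is enclosed by $2m$ of them, and these are nested, say $\gamma_1,\dots,\gamma_{2m}$. The annuli given by Lemma \ref{collar} around $\gamma_1,\gamma_3,\dots$ are separated by $\gamma_2,\gamma_4,\dots$. Choosing one boundary curve of each, we get $m$ disjoint nested curves that satisfy \eqref{trans} and are crossed alternately inward and outward.

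Change variables by the diffeomorphism $x=\xi e^{|\xi|^2}$ of the plane. On the new curves $|\xi|\lesssim1$. Put $u=e^{-|\xi|^2}$ and
$$W(\xi,u)=u^dX(\xi/u),\qquad A(\xi)=(1+2|\xi|^2)I-2\xi\xi^{T}.$$
The map $W$ is a polynomial in $(\xi,u)$, and the transformed field is a positive multiple of $AW$. The eigenvalues of $A$ are $1$ and $1+2|\xi|^2$. On the new curves, \eqref{trans} gives $|W|\gtrsim(u^2+|\xi|^2)^{d/2}\gtrsim1$. Hence $|AW|\lesssim 1$ there, and the normal component of $AW$ has modulus $\gtrsim1$ and alternating signs.

We now replace $u$ by a rational function, as in \cite{CMV}. Let $E_l(t)=\sum_{j\leq l}t^j/j!$. For $0\leq t\leq l/6$ we have
$$0\leq1/E_l(t)-e^{-t}\leq t^{l+1}/(l+1)!\leq2^{-l}.$$
Since $1/E_l$ is decreasing, $|1/E_l(t)-e^{-t}|\leq2e^{-l/6}$ for all $t\geq0$. Replacing $u$ by $1/E_l(|\xi|^2)$ thus changes $AW$ on the curves by $\lesssim e^{-l/6}$. For $l=K^C$ with $C$ large, the bounds above survive.

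Multiplying by $E_l(|\xi|^2)^d\geq1$, we obtain the polynomial field
$$Y(\xi)=A(\xi)\,X\big(\xi E_l(|\xi|^2)\big),$$
of degree at most $K^C$ and norm $\lesssim1$. Together with the new curves, it satisfies the hypotheses of Theorem \ref{core} with a power of $K$ in place of $K$. Therefore $m\leq K^C$.
\end{proof}

\section{Proof of the estimates on closed orbits}\label{s5}

We prove Lemma \ref{orbits}. Fix a closed orbit $\gamma$. The conditions (G1)--(G4) are invariant under $X\mapsto-X$, so we assume $n>0$.

Let $x\in\gamma$ and $\ell=\ell(x)$. By \eqref{scale}, $|a|\leq1/\ell$ on the arcs of length $\ell$ before and after $x$, and neither arc closes up. Integrating \eqref{ode} over the first arc gives $n(x)\geq\ell/e$. On the second arc it gives $n\geq n(x)/e$. Comparing with $\I(X)\lesssim1$, we get
\begin{equation}\label{nbounds}
\frac{\ell(x)}e\leq n(x)\lesssim\frac{\jx^2\log^{3/2}(2+|x|)}{\ell(x)}.
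\end{equation}

\subsection{Closed orbits stay away from the zeros}
Let $z$ be a zero of $X$ and $L=DX(z)$. By (G1)--(G3), $\|L\|\lesssim1$, $|\det L|\gtrsim1$ and $|\tr L|\gtrsim1$. We claim that $\operatorname{dist}(z,\gamma)\gtrsim1$. Dots will denote time derivatives.

Suppose $\det L>0$. Put $y=x-z$ and $V=|Ly|^2+(\det L)|y|^2$. By the Cayley--Hamilton theorem,
$$\big|\dot V-2(\tr L)|Ly|^2\big|\lesssim|y|^3\qquad\text{for }|y|\leq 1.$$
So $V$ is a strict Lyapunov function, in one direction of time, on a sublevel set that contains a disc of radius $\gtrsim1$ around $z$. No closed orbit meets this set.

Suppose $\det L<0$. The eigenvalues are $\lambda>0>-\lambda'$, with $\beta=\min(\lambda,\lambda')\gtrsim1$. Let $(u,v)$ be the coordinates of $x-z$ in a basis of unit eigenvectors, and let $\varrho=\max(|u|,|v|)$. Then $\varrho$ and $|x-z|$ agree up to factors $\lesssim1$. Choose $\varrho_0\gtrsim1$ so small that, on the box $\{\varrho\leq\varrho_0\}$, we have $|x-z|\leq1$, $\varrho\lesssim|X|\lesssim\varrho$, and
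$$|\dot u-\lambda u|\leq\frac{\beta\varrho}{10},\qquad|\dot v+\lambda'v|\leq\frac{\beta\varrho}{10},\qquad|\dv X-\lambda+\lambda'|\leq\frac\beta{10}.$$
Let $\varrho_1$ be the minimum of $\varrho$ on $\gamma$, and assume $\varrho_1<\varrho_0$. At the minimum $|u|=|v|$, since otherwise $\varrho$ is strictly monotone there. Followed backward from this point, $\gamma$ stays in the cone $|v|\geq|u|$, and $|v|$ grows until it reaches $\varrho_0$.

By \eqref{ode}, the function $F=n|X|$ satisfies $\dot F=(\dv X)F+|X|^2$. Hence, on this arc,
$$\frac d{dt}\log\frac F{|v|}\geq\Big(\lambda-\lambda'-\frac\beta{10}\Big)+\Big(\lambda'-\frac\beta{10}\Big)>0 .$$
Where the arc enters the box, $n\gtrsim1$ by \eqref{nbounds}. It follows that $n\gtrsim1$ on the whole arc, and so
$$1\gtrsim\I(X)\gtrsim\int_{\varrho_1}^{\varrho_0}t^{-3/2}\,dt=2\big(\varrho_1^{-1/2}-\varrho_0^{-1/2}\big).$$
Thus $\varrho_1\gtrsim1$, and the claim is proved.

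By (G3) and the quantitative inverse function theorem, there is $\eta'\gtrsim1$ such that any point with $|x|\leq R$ and $|X(x)|\leq\eta'$ lies at distance $\lesssim|X(x)|$ from a zero. With the claim and (G2), this gives $|X|\gtrsim\jx^d$ on $\gamma$. Now \eqref{nbounds} becomes
\begin{equation}\label{nb2}
\jx\lesssim n\lesssim\jx\log^{3/2}(2+|x|).
\end{equation}

\subsection{Closed orbits stay away from infinity}
It remains to show that $H=\max_\gamma\log|x|$ satisfies $H\lesssim1$. We may assume that $H\geq K^C$ with $C$ large. The point is that dilations are approximate symmetries near infinity.

Put $\mu=x\cdot\nu$ and $\chi=x\cdot\nabla\phi$. Euler's identity and (G2) give $|\chi|\lesssim1/|x|$ for $|x|\geq R$. Since $\nu'=-\phi'\tg$, we have $\mu'=-\phi'\,(x\cdot\tg)=a\mu-\chi$. With \eqref{ode}, the ratio $y=\mu/n$ therefore satisfies
$$y'=-\frac{y+\chi}{n}.$$
By \eqref{nb2}, $|y|\lesssim1$ on $\gamma$. At a point $x_0\in\gamma$ with $|x_0|=e^H$ we have $|\mu|=|x_0|$, and so $|y(x_0)|\gtrsim H^{-3/2}$.

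Follow $\gamma$ backward from $x_0$ as long as $|x|>e^{H/2}$, and call the resulting path $\alpha$. On $\alpha$ we have $|\chi|\leq|y(x_0)|/2$, because $H$ is large. So $\log|y|$ grows along $\alpha$ at rate at least $1/(2n)$, and
$$\int_\alpha\frac{ds}n\lesssim\log H .$$
In particular $\alpha$ is finite. It is then a proper arc of $\gamma$ that ends on the circle $|x|=e^{H/2}$. By the Cauchy--Schwarz inequality,
$$\frac{H^2}4\leq\Big(\int_\alpha\frac{ds}{|x|}\Big)^2\leq\int_\alpha\frac{ds}n\int_\alpha\frac{n\,ds}{|x|^2}\lesssim H^{3/2}(\log H)\,\I(X).$$
Hence $H\lesssim1$. Together with \eqref{nb2}, this proves Lemma \ref{orbits}. \qed

\section{Proof of smallness of the displacement on annuli with many cycles}

In this section we prove Theorem \ref{core}. We will use the following consequence of Rolle's theorem (see \cite[Lemma 6.1]{He}).

\begin{lemm}\label{rolle}
If a smooth real function $f$ has at least $p$ zeros in $[0,1]$, then $\sup|f|\leq\sup|f^{(p)}|/p!$ on $[0,1]$.
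\end{lemm}

The hypotheses of Theorem \ref{core} get weaker as $K$ grows, so we may take $K$ to be a large integer. We argue by contradiction, assuming that $m$ exceeds a sufficiently large power of $K$. Put
$$\ep=e^{-K},\qquad\rho=e^{-3K^2},\qquad\omega=e^{-4K^2},\qquad\delta=e^{-K^3}.$$
On the disc $\{|x|\leq2e^K\}$ we have $|DY|\leq e^{2K^2}$. Hence
\begin{equation}\label{flat}
|Y(y)-Y(x)|\leq e^{-K^2}\qquad\text{if }|x|\leq e^K,\ |y-x|\leq\rho .
\end{equation}
If also $|Y(x)|\geq\ep/2$, the directions of $Y(x)$ and $Y(y)$ differ by at most $\ep^3$.

\begin{lemm}\label{push}
Consider an arc of a trajectory of $Y$ or of $-Y$, of length $\rho/2$. Suppose it starts at a point $x$ with $|x|\leq e^K$ and $|Y(x)|\geq\ep/2$. Let $\Omega$ be the component of $\R^2\setminus\Gamma_i$ into which this field points. If $x\in\overline\Omega$, then the closed disc of radius $\omega$ around the endpoint of the arc lies in $\Omega$.
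\end{lemm}

\begin{proof}
By \eqref{flat}, the segment from $x$ to any point of that disc makes everywhere an angle less than $\ep/2$ with the field. It can therefore cross $\Gamma_i$ only into $\Omega$.
\end{proof}

\subsection{A system of algebraic sections}
Regard $Y=(Y^{(1)},Y^{(2)})$ as a derivation. Let $r=K^3$ and consider the polynomials
$$g_{i,l}=Y^l x_i,\qquad i=1,2,\quad 0\leq l\leq r .$$
They are the time derivatives of the coordinates along the flow. Their degrees are at most $K^C$, and their moduli on $\{|x|\leq e^K\}$ are at most $\exp(K^C)$. Put $T=e^{3K}$ and $\kappa=T^{-r}$. Let $\Sigma$ be the union of the level curves
$$\{g_{i,l}=\pm2^j\kappa\},\qquad j=0,1,2,\dots,$$
where $g_{i,l}$ is nonconstant, and $j$ runs until $2^j\kappa$ exceeds that bound. Then $\Sigma$ is an algebraic curve of degree at most $K^C$. On the closure of a connected subset of $\{|x|\leq e^K\}\setminus\Sigma$, each $g=g_{i,l}$ satisfies
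\begin{equation}\label{band}
|g|\leq\kappa\qquad\text{or}\qquad g\text{ has constant sign and }\sup|g|\leq2\inf|g| .
\end{equation}

By Section \ref{semi}, we can partition $\Sigma$ into $K^C$ points, called vertices, and $K^C$ simple open arcs whose ends are vertices or lie at infinity. We arrange that each arc is a smooth graph of slope at most $1$ in modulus over one of the coordinate axes. We also arrange that, with $\mathsf e$ its unit tangent, one of the following holds along the whole arc:
\begin{enumerate}
\item[(a)] $Y=0$;
\item[(b)] $|\mathsf e\wedge Y|<\frac\ep2|Y|$;
\item[(c)] $Y\neq0$ and $|\mathsf e\wedge Y|\geq\frac\ep2|Y|$.
\end{enumerate}

Let $\A_i$ be the closed annulus between $\Gamma_i$ and $\Gamma_{i+1}$. It traps trajectories in one direction of time. An arc of type (b), oriented along $Y$, crosses each $\Gamma_i$ in the same direction as $Y$. So it cannot meet both boundary curves of one $\A_i$, and it meets at most two of the annuli. The same is true of a vertex. It is also true of each of the $K^C$ components of $\{|Y|\leq\ep/2\}$, which miss the curves $\Gamma_i$.

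Hence there are at least $m/K^C$ consecutive annuli $\A_a,\dots,\A_b$ that meet none of these objects. Call their union $\A^+$. By the Poincar\'e--Bendixson theorem, each of them contains a closed orbit $\gamma_i$. It separates $\Gamma_i$ from $\Gamma_{i+1}$, because $\A_i$ contains no zero of $Y$. Lemma \ref{push}, applied in the appropriate direction of time, gives
\begin{equation}\label{apart}
\operatorname{dist}(\gamma_i,\Gamma_j)\geq\omega\qquad\text{for }a\leq i\leq b\text{ and all }j .
\end{equation}

Let $\A$ be the closed annulus between $\gamma_a$ and $\gamma_b$. It is invariant under the flow. Any arc of $\Sigma$ that meets $\A$ is of type (c), and has both ends outside $\A^+$. As it meets each closed orbit at most once, it intersects $\A$ in a single compact arc joining $\gamma_a$ to $\gamma_b$. We call these compact arcs \emph{sections}, and label them $\sigma_j$, $j\in\Z/J\Z$, in the order in which $\gamma_a$ meets them. Here $J\leq K^C$.

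There are points of $\gamma_a$ where $Y^{(1)}\geq\ep/2$, and points where $Y^{(1)}\leq-\ep/2$. So $J\geq2$, and the sections cut $\A$ into closed curvilinear rectangles $\mathcal R_j$. The field enters $\mathcal R_j$ through $\sigma_j$ and leaves through $\sigma_{j+1}$, and \eqref{band} holds on each $\mathcal R_j$. In particular, one component of $Y$ has constant sign and modulus at least $\ep/8$ on $\mathcal R_j$. Every trajectory therefore crosses $\mathcal R_j$ in time at most $16e^{2K}\leq T$.

By \eqref{band} again, $Y^{(1)}\geq\ep/4$ on some rectangle and $Y^{(1)}\leq-\ep/4$ on another. A \emph{full turn}, by which we mean an arc of trajectory from a section to itself, crosses both. With \eqref{flat} and \eqref{band}, this shows the following.
\begin{equation}\label{turn}
\parbox{0.85\textwidth}{An arc of trajectory of length at most $\rho$, followed by a (possibly trivial) arc inside one rectangle, contains no full turn.}
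\end{equation}

Parametrize $\sigma_j$ by $s\in I_j\subset[-e^K,e^K]$, where $s$ is the relevant coordinate, with the sign that makes it increase from $\gamma_a$ to $\gamma_b$. Then $|s-s'|\leq|\sigma_j(s)-\sigma_j(s')|\leq2|s-s'|$. The flow defines increasing homeomorphisms $h_j:I_j\to I_{j+1}$, and $h=h_{J-1}\circ\dots\circ h_0$ is the return map to $\sigma_0$.

\begin{lemm}\label{displ}
There are points $s_{a+1}<\dots<s_b$ in $I_0$, with $\sigma_0(s_i)\in\Gamma_i$, such that $(-1)^i(h(s_i)-s_i)\geq\omega/2$.
\end{lemm}

\begin{proof}
Let $i$ be even, so that $Y$ points outward on $\Gamma_i$. Let $s_i$ be the least parameter with $\sigma_0(s_i)\in\Gamma_i$. The points of $\sigma_0$ with smaller parameter lie inside $\Gamma_i$. By \eqref{turn}, the full turn starting at $\sigma_0(s_i)$ has length greater than $\rho$. Applying Lemma \ref{push} to its last part, we see that the disc of radius $\omega$ around $\sigma_0(h(s_i))$ lies outside $\Gamma_i$. Hence $h(s_i)-s_i\geq\omega/2$.

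For odd $i$ we take the greatest parameter and argue in the same way. The points $s_i$ increase with $i$ because the orbits $\gamma_i$ separate them.
\end{proof}

\subsection{The transition maps are almost algebraic}

\begin{lemm}\label{alg}
For each $j$ there is a simple function $f_j:I_j\to\R$ with $|f_j-h_j|\leq C\delta/\ep$.
\end{lemm}

\begin{proof}
Let $\Phi_t$ be the flow. Fix $P=\sigma_j(s)$, and let $t_P\leq T$ be the time that $P$ needs to cross $\mathcal R_j$. For a fixed coordinate $i$, put
$$A_l=t_P^{\,l}\sup_{0\leq t\leq t_P}|g_{i,l}(\Phi_t(P))| .$$
Apply \eqref{band} to $g_{i,l+1}$. In the first case $A_{l+1}\leq T^r\kappa=1$. In the second case, integration in time gives $A_{l+1}\leq4A_l$. Since $A_0\leq e^K$, we get $A_r\leq4^re^K$.

Let $\mathcal T(P,t)$ be the Taylor polynomial of the flow, with coordinates $\sum_{l<r}g_{i,l}(P)t^l/l!$. It is a polynomial in $(P,t)$ of degree at most $K^C$. By Taylor's formula,
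\begin{equation}\label{taylor}
|\mathcal T(P,t)-\Phi_t(P)|\leq2\cdot4^re^K/r!\leq\delta\qquad\text{for }0\leq t\leq t_P .
\end{equation}
Let $t^*$ be the least $t\geq0$ with $\operatorname{dist}(\mathcal T(P,t),\sigma_{j+1})\leq\delta$. By \eqref{taylor}, it exists and $t^*\leq t_P$. Define $f_j(s)$ to be the least $s'\in I_{j+1}$ with $|\sigma_{j+1}(s')-\mathcal T(P,t^*)|\leq\delta$. This is a first order definition of bounded length, so $f_j$ is simple.

The points $P_0=\sigma_{j+1}(f_j(s))$ and $P_1=\Phi_{t^*}(P)\in\mathcal R_j$ are at distance at most $2\delta$. Use orthonormal coordinates $(u,v)$ centered at $P_0$, with the $u$-axis along $Y(P_0)$. By \eqref{apart}, the arc of $\Sigma$ that contains $\sigma_{j+1}$ continues for a length at least $\omega$ on both sides of $P_0$. By (c) and \eqref{flat}, it contains a graph $u=u(v)$ over $|v|\leq3\delta$, of slope at most $3/\ep$. The trajectory through $P_1$ is a graph $v=v(u)$ over $|u|\leq10\delta/\ep$, of slope at most $2\ep^3$, and on it $|v|\leq3\delta$.

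By the intermediate value theorem, the two graphs meet at a point $P_2$. Since $\A$ is invariant, $P_2\in\sigma_{j+1}$. The arc of trajectory between $P_1$ and $P_2$ has length at most $C\delta/\ep<\rho$. By \eqref{turn}, $P_2$ can be neither an earlier nor a later crossing of $\sigma_{j+1}$ than $\Phi_{t_P}(P)$. Thus $P_2=\sigma_{j+1}(h_j(s))$, and $|P_2-P_0|\leq C\delta/\ep$.
\end{proof}

The composition of the functions $f_j$ may have degree exponential in $J$. We avoid this by making each factor almost affine. Put $\eta=1/(40J)$.

\begin{lemm}\label{affine}
For each $j$ there is a set of at most $K^C$ real numbers, called cut points, with the following property. Let $[\alpha,\alpha+L]\subset I_j$ contain no cut point, with $L\geq\omega/2$. Then $f_j$ extends holomorphically from this interval to the disc $|s-\alpha|\leq10L$, and on this disc
$$|f_j'(s)-f_j'(\alpha)|\leq\eta\,|f_j'(\alpha)| .$$
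\end{lemm}

\begin{proof}
By Section \ref{semi}, $f_j$ consists of $K^C$ analytic pieces of algebraic functions of degree at most $K^C$. Let $S\subset\C$ consist of the endpoints of the pieces, the branch points and poles of these algebraic functions, and the zeros of the derivatives of the nonconstant ones. Then $\#S\leq K^C$.

On a disc $\Delta$ centered on $I_j$ and disjoint from $S$, the function $f_j$ continues holomorphically. Its derivative is either constant, or it has no zeros and, by B\'ezout's theorem, takes each value at most $D\leq K^C$ times. In the second case the image of $\log f_j'$ contains no disc of radius $\pi(D+1)$. Bloch's theorem then gives
\begin{equation}\label{bloch}
|f_j''(s)/f_j'(s)|\leq CD/\operatorname{dist}(s,\partial\Delta).
\end{equation}

Let $\lambda=C_0D/\eta$, with $C_0$ a large absolute constant. For each $\zeta\in S$, take as cut points
$$\operatorname{Re}\zeta\quad\text{and}\quad\operatorname{Re}\zeta\pm\tfrac\omega4(1+1/\lambda)^l,\qquad l=0,1,2,\dots,$$
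until $\frac\omega4(1+1/\lambda)^l$ exceeds $2\lambda e^K$. There are at most $K^C$ of them. An interval in $I_j$ of length $L\geq\omega/2$ without cut points is at distance at least $\lambda L$ from $S$. We conclude by integrating \eqref{bloch}, with $\Delta$ the open disc of radius $\lambda L$ around $\alpha$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[\textbf{Proof of Theorem \ref{core}}]
The closed orbits $\gamma_a,\dots,\gamma_b$ meet all the sections in the same order. Each cut point in $I_j$ gives a point of $\sigma_j$, which lies in at most two of the closed annuli between consecutive orbits. There are only $K^C$ such points on all the sections together. So there are indices $a\leq a'<b'\leq b$, with $b'-a'\geq m/K^C$, such that the closed annulus between $\gamma_{a'}$ and $\gamma_{b'}$ contains none of them.

This annulus meets $\sigma_j$ in a parameter interval $[\alpha_j,\alpha_j+L_j]$. By \eqref{apart}, $\omega/2\leq L_j\leq2e^K$. The map $h_j$ sends each of these intervals onto the next. Normalize by putting
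$$H_j(z)=\frac{h_j(\alpha_j+L_jz)-\alpha_{j+1}}{L_{j+1}},\qquad G_j(z)=\frac{f_j(\alpha_j+L_jz)-\alpha_{j+1}}{L_{j+1}}.$$
Then $H_j$ maps $[0,1]$ to itself and fixes the endpoints. By Lemma \ref{alg}, $|G_j-H_j|\leq\delta_1:=e^{-K^3/2}$ on $[0,1]$. In particular $|G_j(0)|\leq\delta_1$ and $|G_j(1)-1|\leq\delta_1$. Note that $\delta_1$ is much smaller than $\eta$. So Lemma \ref{affine} shows that $G_j$ is holomorphic on $|z|\leq10$, and that on this disc
$$|G_j'-1|\leq3\eta,\qquad|G_j(z)-z|\leq31\eta .$$

Since $J\eta=1/40$, the composition $G=G_{J-1}\circ\dots\circ G_0$ is holomorphic on $|z|\leq9$, and $|G(z)-z|\leq1$ there. On $[0,1]$ it is real, and it differs from the normalized return map $H=H_{J-1}\circ\dots\circ H_0$ by at most
$$(1+3\eta)^JJ\delta_1\leq2J\delta_1 .$$

By Lemma \ref{displ}, there are $b'-a'$ increasing points of $[0,1]$ at which $H(z)-z$ alternates in sign and has modulus at least $\omega/(4e^K)\geq e^{-5K^2}$. This is much larger than $2J\delta_1$. Hence $f(z)=G(z)-z$ has at least $p=b'-a'-1$ zeros in $[0,1]$, and $\sup_{[0,1]}|f|\geq\frac12e^{-5K^2}$. Lemma \ref{rolle} and Cauchy's estimates now give
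$$\tfrac12e^{-5K^2}\leq\sup_{[0,1]}|f|\leq\sup_{[0,1]}\frac{|f^{(p)}|}{p!}\leq8^{-p}.$$
Therefore $p\leq3K^2$. Since $p+1\geq m/K^C$, this contradicts the assumption that $m$ exceeds a sufficiently large power of $K$.
\end{proof}

\section{Proof in the case of general ensembles}

\begin{proof}[\textbf{Proof of Theorem \ref{general}}]
The number $N(X)$ depends only on $X/\|X\|$, which is uniformly distributed for the standard Gaussian field. Theorem \ref{main}, with $B+k$ in place of $k$, gives
$$\mathbb P\{N>(d+B+k)^C\}\leq e^Be^{-(B+k)}=e^{-k}.$$
For integers $m\geq1$, let $A_m$ be the event $(d+B+m)^C<N\leq(d+B+m+1)^C$. Then $\mathbb P(A_m)\leq e^{-m}$, and $N$ is almost surely finite. So
$$\mathbb E\,N^q\leq\sum_{m\geq0}(d+B+m+1)^{Cq}e^{-m}\leq(d+B+1)^{Cq}\sum_{m\geq0}(m+1)^{Cq}e^{-m}\leq(d+B+q)^{C'q},$$
with another absolute constant $C'$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{kostlan}}]
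Let $D=(d+1)(d+2)=\dim\V_d$. The Kostlan--Shub--Smale field is the image of the standard Gaussian field under a diagonal matrix $\Lambda$ with entries in $[1,3^{d/2}]$. The density of its direction at a unit vector $v$ is
$$(\det\Lambda)^{-1}\|\Lambda^{-1}v\|^{-D}\leq3^{dD/2}.$$
So Theorem \ref{general} applies with $B\leq Cd^3$.
\end{proof}

Finally, let $\|X_0\|\leq1$ and $r\leq1$. The uniform law on the ball of radius $r$ around $X_0$ is at most $(2/r)^D$ times the uniform law on the ball of radius $2$ around the origin. Theorem \ref{general} then applies with $B=D\log(2/r)$, which gives the bound stated in the introduction.

\end{document}
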